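\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Hy{{\mathbb H}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\QI{\operatorname{QI}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The Large Scale Geometry of Surface Bundles over Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a {\em surface bundle} we mean an oriented bundle $S\to E\to B$ whose fiber and base are closed surfaces of genus at least two. The total space is an aspherical $4$-manifold, and its fundamental group is an extension
$$1\to \pi_1S\to \pi_1E\to \pi_1B\to 1$$
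determined by the monodromy $\rho:\pi_1B\to \Mod(S)\subset\Out(\pi_1S)$. Among these manifolds are the projective surfaces of positive signature found by Kodaira \cite{Ko} and Atiyah \cite{At}. How much of $\rho$ is visible in the large scale geometry of $\pi_1E$? In particular, is the signature visible?

Write $H=\rho(\pi_1B)$ for the {\em monodromy group}, and $\Gamma_H$ for its preimage in $\Aut(\pi_1S)$, an extension of $H$ by $\pi_1S$. The groups $\Gamma_H$ are known to be very rigid. Farb and Mosher \cite{FM} proved that for Schottky groups $H$ they are quasi-isometric only when commensurable. Mosher \cite{Mo} found all the {\em fiber respecting} self quasi-isometries of $\Gamma_H$, meaning those which coarsely permute the cosets of $\pi_1S$, whenever $H$ contains a pseudo-Anosov element. These results concern $\pi_1E$ itself only when $\rho$ is injective.

Bundles over trees can behave quite differently. Whyte \cite{Wh2} proved that the groups $BS(m,n)$ with $1<m<n$ are all quasi-isometric, by building quasi-isometries of trees which coarsely preserve a height function. In \cite{Wh3} he extended this to other bundles over trees. He showed, for instance, that a group $\Z^n\rtimes F$, with $F$ free and acting unfaithfully, is determined up to quasi-isometry by the image of $F$. That paper also treats some bases of higher dimension, but does not extend this flexibility to them.

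We extend it to bundles over closed surfaces. This settles the classification of surface bundles up to fiber respecting quasi-isometry whenever the monodromy group contains a pseudo-Anosov element, and reduces it to the groups $\Gamma_H$ in general.

\begin{theorem}[Classification of Surface Bundles]\label{class}
Let $E$ and $E'$ be surface bundles with monodromy groups $H$ and $H'$. There is a fiber respecting quasi-isometry $\pi_1E\to\pi_1E'$ if and only if both of the following hold:
\begin{enumerate}
\item The two monodromies are both injective or both noninjective.
\item There is a fiber respecting quasi-isometry $\Gamma_H\to\Gamma_{H'}$.
\end{enumerate}
If $H$ contains a pseudo-Anosov element, then $(2)$ holds if and only if there is an isomorphism between finite index subgroups of $\Gamma_H$ and $\Gamma_{H'}$ under which the fiber subgroups are commensurable.
\end{theorem}

\begin{corollary}[Only the Image Matters]\label{image}
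Two surface bundles with fiber $S$, with noninjective monodromies, and with commensurable monodromy groups have quasi-isometric fundamental groups. In particular, all bundles whose monodromy group has finite index in $\Mod(S)$ lie in one quasi-isometry class.
\end{corollary}

Whyte \cite{Wh1} used free products to show that the sign of the Euler characteristic $\chi$ of a group is not a quasi-isometry invariant. Corollary \ref{image} answers the corresponding question for the signature $\sigma$ of a closed aspherical manifold. We know of no earlier example.

\begin{corollary}[Noninvariance of the Signature]\label{sig}
Let $E$ be a surface bundle with noninjective monodromy. For every rational $t\in[-1,1]$ there is a surface bundle $E_t$ with $\pi_1E_t$ quasi-isometric to $\pi_1E$ and
$$\frac{\sigma(E_t)}{\chi(E_t)}=t\,\frac{\sigma(E)}{\chi(E)}.$$
In particular, there is an aspherical complex projective surface of positive signature whose fundamental group is quasi-isometric to that of a closed aspherical $4$-manifold of signature zero.
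\end{corollary}

The qualifier ``fiber respecting'' limits the ``only if'' half of Theorem \ref{class}. A $4$-manifold can fiber in several ways, and we do not determine when all quasi-isometries respect the fibers. The two corollaries concern ordinary quasi-isometries and carry no such restriction. The last sentence of Theorem \ref{class} relies on Mosher's theorem, and nothing else in the paper does.

\subsection{Outline}

We regard the monodromy as a height function on the hyperbolic plane, with values in $H$. In \S\ref{models} we show that a quasi-isometry of the bases which coarsely preserves height induces a quasi-isometry of the bundles. The main work, in \S\ref{construct}, is to prove that such maps exist.

\begin{theorem}[Lifting Theorem]\label{lift}
Let $\Lambda$ and $\Lambda'$ be fundamental groups of closed orientable hyperbolic surfaces. Let $\rho:\Lambda\to Q$ and $\rho':\Lambda'\to Q'$ be surjections with nontrivial kernels. For every quasi-isometry $\psi:Q\to Q'$ there is a quasi-isometry $f:\Lambda\to\Lambda'$ such that $\rho'\circ f$ is at bounded distance from $\psi\circ\rho$.
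\end{theorem}

The strategy is that of \cite{Wh2}: decompose both spaces along lines on which the height is under control, and match what branches off the lines, allowing a bounded displacement along them. Related piece by piece constructions appear in the work of Behrstock and Neumann \cite{BN} on fattened trees and of Cashen \cite{Ca} on tubular groups.

Two things are different in the plane. First, the decomposition cannot in general be equivariant. The monodromy of a bundle of nonzero signature does not factor through a free group, even virtually. We instead cut along rays of bounded height, chosen one generation at a time. Second, the matching must preserve order, so Hall's theorem is not available. We instead arrange that the heights on the two sides oscillate along the same path in $Q'$, and shift one side by half a period.

In \S\ref{classify} we deduce Theorem \ref{class} and its corollaries. In \S\ref{other} we apply the Lifting Theorem to other fibers and to subgroups of products of surface groups.

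\section{The geometric models}\label{models}

Finitely generated groups carry left invariant word metrics. We write $f\approx g$ when two maps are at finite distance. We often use the following fact: if $A$ is a finitely generated subgroup of a finitely generated group $A'$, then a set of pairs of elements of $A$ is at uniformly bounded distance in $A$ if and only if it is so in $A'$.

\subsection{Fiber products}

Let $P$ and $P'$ be finitely generated groups with finitely generated normal subgroups $N$ and $N'$. A quasi-isometry $\Phi:P\to P'$ is {\em fiber respecting} if it takes each coset of $N$ to within uniformly bounded Hausdorff distance of a coset of $N'$. Its coarse inverse is then also fiber respecting, and $\Phi$ induces a quasi-isometry between $Q=P/N$ and $Q'=P'/N'$.

Given a surjection $\rho:\Lambda\to Q$ with $\Lambda$ finitely generated, put
$$P\times_Q\Lambda=\{(\alpha,\gamma)\in P\times\Lambda : \alpha N=\rho(\gamma)\}.$$
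This is an extension of $\Lambda$ by $N$. For a surface bundle, let $\bar g\in\Gamma_H$ denote the action of $g\in\pi_1E$ on $\pi_1S$ by conjugation. Since $\pi_1S$ has trivial center, this action and the projection to the base give an isomorphism
$$\pi_1E\cong\Gamma_H\times_H\pi_1B.$$

\begin{proposition}\label{extend}
Let $\Phi:P\to P'$ be a fiber respecting quasi-isometry inducing $\psi:Q\to Q'$. Let $\rho:\Lambda\to Q$ and $\rho':\Lambda'\to Q'$ be surjections, and let $f:\Lambda\to\Lambda'$ be a quasi-isometry with $\rho'\circ f\approx\psi\circ\rho$. Then there is a fiber respecting quasi-isometry from $G=P\times_Q\Lambda$ to $G'=P'\times_{Q'}\Lambda'$.
\end{proposition}

\begin{proof}
For $(\alpha,\gamma)\in G$, the points $\Phi(\alpha)N'$ and $\rho'(f(\gamma))$ are at uniformly bounded distance in $Q'$. So there is $e\in P'$ of uniformly bounded length with $(\Phi(\alpha)e,f(\gamma))\in G'$. Call this point $F(\alpha,\gamma)$. Coarse inverses of $\Phi$ and $f$ give a map $F':G'\to G$ in the same way.

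In the metrics of the ambient direct products, $F$ is at bounded distance from $\Phi\times f$, and $F'$ from its coarse inverse. By the fact recalled above, $F$ and $F'$ take adjacent points to points at bounded distance in $G'$ and $G$, and both compositions are at bounded distance from the identity. Thus $F$ is a quasi-isometry. Both $F$ and $F'$ take cosets into cosets, so $F$ is fiber respecting.
\end{proof}

\subsection{Height functions on the hyperbolic plane}

Let $\Hy=\{(x,y):y>0\}$ be the hyperbolic plane, and call $\{0\}\times(0,\infty)$ the {\em axis}. An {\em interval} is a compact interval in $\R$ of positive length. The {\em top} of an interval $I$ is the point $z_I=(\text{midpoint of }I,\,|I|)$.

Let $Y$ be the vertex set of a connected graph, with the path metric. A {\em height function} is a map $h:\Hy\to Y$ such that, for some $L$,
$$d(h(z),h(w))\le L\,d(z,w)+L.$$
The height of an interval is $h(I)=h(z_I)$. If $J\subset I$, then $d(z_I,z_J)\le \frac12+\log(|I|/|J|)$, and so
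\begin{equation}\label{lip}
d(h(I),h(J))\le L\bigl(2+\log(|I|/|J|)\bigr).
\end{equation}

Given a constant $D$, say that $x\in\R$ is {\em $r$-level} if $h$ has diameter at most $D$ on the ray $\{x\}\times(0,r]$. An $r$-level point is $r'$-level for all $r'\le r$. An interval $I$ is {\em level} if both its endpoints are $|I|$-level.

\medskip
\noindent{\bf Definition.} A height function $h$ is {\em folded} if, for some $D$, the following hold.
\begin{enumerate}
\item[(F0)] $h$ is bounded on the axis.
\item[(F1)] Every interval $I$ contains a $100|I|$-level point.
\item[(F2)] For each $R$ there is $\epsilon(R)\in(0,1]$ such that, whenever $d(q,h(I))\le R$, there is an interval $J\subset I$ with $|J|\ge\epsilon(R)|I|$ and $d(q,h(J))\le D$.
\end{enumerate}

\medskip
It is essential that $D$ does not depend on $R$. The composition of a folded height function with a quasi-isometry $Y\to Y'$ is folded, with new constants.

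Now let $\rho:\Lambda\to Q$ be as in Theorem \ref{lift}. Realize $\Lambda$ as a cocompact lattice in $PSL_2(\R)$, conjugated so that some nontrivial $k\in\ker\rho$ translates along the axis. Put $o=(0,1)$. For $z\in\Hy$ choose a closest orbit point $\gamma_zo$, and set $h_\rho(z)=\rho(\gamma_z)$. This is a height function with values in a Cayley graph of $Q$, and $h_\rho(\gamma o)=\rho(\gamma)$.

\begin{proposition}\label{folded}
The height function $h_\rho$ is folded.
\end{proposition}

\begin{proof}
Each point of the $\gamma$-translate of the axis is within bounded distance of some $\gamma k^no$, where the height is $\rho(\gamma)$. So $h_\rho$ has uniformly bounded diameter on the translates of the axis. This includes (F0).

Fix a compact set $\mathcal K$ with $\Lambda\mathcal K=PSL_2(\R)$. Given $I$, let $g_I$ be the increasing affine map taking $[0,1]$ to $I$, viewed as an isometry of $\Hy$. Write $g_I=\gamma\kappa$ with $\gamma\in\Lambda$ and $\kappa\in\mathcal K$. Then $z_I$ is within bounded distance of $\gamma o$.

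The orbit of the boundary point $0$ is dense in $\partial\Hy$, so there is $\delta\in\Lambda$ with $\kappa^{-1}\delta(0)\in(0,1)$. This is an open condition on $\kappa$, so $\delta$ can be taken from a fixed finite set. The point $x=\gamma\delta(0)$ lies in $I$. The rays $\{x\}\times(0,100|I|]$ and $\gamma\delta(\{0\}\times(0,1])$ have the same ideal endpoint, and their initial points are at bounded distance. They are therefore at bounded Hausdorff distance, which proves (F1).

A nontrivial normal subgroup of $\Lambda$ has limit set $\partial\Hy$. So for each $s\in Q$, the set $\rho^{-1}(s)o$ accumulates at every boundary point. Hence there is $\delta\in\rho^{-1}(s)$ such that $\kappa^{-1}\delta o$ lies in the open set $\{y<\min(x,1-x)\}$. For fixed $s$, finitely many $\delta$ again serve for all $\kappa$, so the second coordinate of $\kappa^{-1}\delta o$ is at least some $\epsilon_s>0$. Thus $\gamma\delta o=g_I(\kappa^{-1}\delta o)$ is the top of an interval $J\subset I$ with $|J|\ge\epsilon_s|I|$ and $h_\rho(J)=\rho(\gamma)s$. If $d(q,h_\rho(I))\le R$, then $s=\rho(\gamma)^{-1}q$ lies in a finite set depending only on $R$. This proves (F2).
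\end{proof}

\section{Constructing quasi-isometries}\label{construct}

\begin{theorem}[Uniqueness of Folded Height Functions]\label{unique}
If $h,h':\Hy\to Y$ are folded, then there is a quasi-isometry $f:\Hy\to\Hy$ with $h'\circ f\approx h$.
\end{theorem}

Theorem \ref{lift} follows by applying this to $\psi\circ h_\rho$ and $h_{\rho'}$, since the orbit maps are quasi-isometries.

Choose $L$, $D$ and $\epsilon(\cdot)$ to work for both $h$ and $h'$. Call a constant {\em absolute} if it depends only on these data. Heights and levelness of primed intervals always refer to $h'$. Put $t_I(x)=d(x,\R\setminus I)$.

\begin{lemma}[The Main Lemma]\label{main}
For every sufficiently large integer $C$ there is an $M$ with the following property. Let $I$ and $I'$ be level intervals with $d(h(I),h'(I'))\le C$. Then their interiors are the unions of increasing sequences of consecutive level intervals $(J_n)_{n\in\Z}$ and $(J_n')_{n\in\Z}$ such that:
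\begin{enumerate}
\item[(a)] $d(h(J_n),h'(J'_n))\le C$;
\item[(b)] $|J_n|\le t_I(x)\le M|J_n|$ for all $x\in J_n$, and likewise for $J_n'\subset I'$;
\item[(c)] $M^{-1}\,|I'|/|I|\le |J'_n|/|J_n|\le M\,|I'|/|I|$.
\end{enumerate}
\end{lemma}

We first derive the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{unique}]
We build two isomorphic family trees of subsets of $\R$, writing $I'$ for the partner of $I$. On both sides the root is $\R$, with $t_\R=\infty$, and its children are $(-\infty,0]$ and $[0,\infty)$. These three sets are their own partners.

For $j\in\Z$ and $s=(3/2)^j$, use (F1) to choose a $10s$-level point $x_j$ within $s/20$ of $s$. The children of $[0,\infty)$ are the intervals $[x_j,x_{j+1}]$, of lengths between $3s/8$ and $5s/8$. They are level, and their tops are within bounded distance of the axis. Do the same for $h'$, pair the intervals with the same index, and treat $(-\infty,0]$ symmetrically. By (F0), we can fix $C$ so large that Lemma \ref{main} applies and these pairs satisfy (a). They satisfy (b) and (c) for any $M\ge5$, if we read $|I'|/|I|$ as $1$. All later generations are supplied by Lemma \ref{main}, with the same $C$ and $M$.

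Let $a_I$ be the increasing affine map taking $I$ to $I'$, and let $\lambda_I$ be its slope. For the three unbounded sets take $a_I$ to be the identity. Let $\varphi_I:\R\to\R$ equal $a_J$ on each child $J$ of $I$, and $a_I$ elsewhere. By (c), $\varphi_I$ is a homeomorphism with slopes between $\lambda_I/M$ and $M\lambda_I$. Hence
$$F_I(x,y)=(\varphi_I(x),\lambda_Iy)$$
is an $M$-bilipschitz homeomorphism of $\Hy$. Put
$$\Delta_I=\{(x,y): y\le t_I(x)\},\qquad P_I=\Delta_I\setminus\bigcup_{J\text{ a child of }I}\Delta_J.$$
The sets $\Delta_J$ of siblings are disjoint. By (b), a child of a compact interval $I$ has length at most $|I|/3$. So the sets $P_I$ partition $\Hy$. Define $f=F_I$ on $P_I$. Exchanging the two sides gives a map $f'$, which equals $F_I^{-1}$ on $P_{I'}$.

\smallskip
{\em Step 1. If $J$ is a child of $I$, then $F_I$ and $F_J$ are within $2M+\log M$ of each other on $\partial\Delta_J$.}

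On this curve $y=t_J(x)$ and $F_I(x,y)=(a_J(x),\lambda_Iy)$. The maps $a_J$ and $\varphi_J$ are $M\lambda_J$-Lipschitz and agree at the endpoints of $J$. So they differ at $x$ by at most $2M\lambda_Jy$. Also $|\log(\lambda_J/\lambda_I)|\le\log M$, and the claim follows.

\smallskip
{\em Step 2. For each $r$ there is $B(r)$ such that $d(f(z),F_I(z))\le B(r)$ whenever $d(z,P_I)\le r$.}

If $J$ is a child of a member $A\ne\R$ of the family, then $y\le t_A(x)/2$ on $\Delta_J$, by (b). The function $\log(t_A(x)/y)$ is $2$-Lipschitz along paths in $\Delta_A$ and vanishes on $\partial\Delta_A$. So every path from $\Delta_J$ to $\partial\Delta_A$ has length at least $1/3$.

Now let $z\in P_{I_*}$, and join $z$ to $P_I$ by a path of length at most $r+1$. For each edge between $I$ and $I_*$ in the family tree, this path meets $\partial\Delta_J$, where $J$ is the child end of the edge. These $J$ form at most two nested chains, so there are at most $6r+8$ of them. By Step 1, the two maps at the ends of each such edge differ at $z$ by at most $2M+\log M+2M(r+1)$. Summing over the edges proves the claim.

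It follows that $f$ is coarsely Lipschitz. By symmetry, so is $f'$.

\smallskip
{\em Step 3. If $z\in P_I$, then a vertical segment of length at most $\log M$ joins $f(z)$ to $P_{I'}$.}

This is trivial for $I=\R$. Otherwise $z=(x,y)$, where $x$ lies in a child $J$ and $t_J(x)<y\le t_I(x)$. Then $f(z)=(x',y')$ with $x'\in J'$, and
$$M^{-1}t_{J'}(x')<y'\le M\,t_{I'}(x').$$
The part of $P_{I'}$ above $x'$ is the nonempty segment $t_{J'}(x')<y\le t_{I'}(x')$, which gives the claim.

By Step 2 for $f'$, the point $f'(f(z))$ is within $B(\log M)$ of $F_I^{-1}(f(z))=z$. The other composition is treated in the same way. So $f$ is a quasi-isometry.

\smallskip
{\em Step 4. We have $h'\circ f\approx h$.}

The set $P_\R=\{y>|x|\}$ lies within distance $1$ of the axis, and $f$ is the identity on it. There the claim follows from (F0).

Otherwise let $z=(x,y)$ and $J$ be as in Step 3, and let $u$ be the endpoint of $J$ nearest to $x$. Then $z$ is within distance $1$ of $(u,y)$. If $y\le|J|$, then $h(u,y)$ is within $D$ of $h(u,|J|)$, because $J$ is level. If $y>|J|$, then $y\le M|J|$ by (b), so $(u,y)$ is within $\log M$ of $(u,|J|)$. In both cases $h(z)$ is uniformly close to $h(J)$. By Step 3 and the same argument, $h'(f(z))$ is uniformly close to $h'(J')$. Now apply (a).
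\end{proof}

It remains to prove Lemma \ref{main}. Cutting an interval changes heights by a bounded amount, and the difficulty is to keep these errors from accumulating. We first show that the heights of the pieces can be made to follow any given path, with an error independent of the length of the path. We then match the pieces.

\subsection{Cutting along level rays}

\begin{lemma}\label{cut}
There is an absolute constant $D_1$ such that every level interval $I$ can be cut, in each of the following ways, into level intervals whose heights are within $D_1$ of $h(I)$.
\begin{enumerate}
\item The interior of $I$ is the union of an increasing sequence of consecutive intervals $(W_j)_{j\in\Z}$ such that, for $x\in W_j$,
$$\tfrac18(2/3)^{|j|}|I|\le|W_j|\le t_I(x)\le(2/3)^{|j|}|I|.$$
\item For any $n\ge1$, $I$ is the union of exactly $n$ consecutive intervals, each of length at least $\frac18(2/3)^n|I|$.
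\end{enumerate}
\end{lemma}

\begin{proof}
Use affine coordinates in which $I=[0,1]$. Put $s_j=\frac12(2/3)^{|j|}$. Let $u_j=s_j$ for $j\le0$, and $u_j=1-s_j$ for $j\ge0$. By (F1) there is a $10s_j$-level point $x_j$ within $s_j/20$ of $u_j$. Put $W_j=[x_j,x_{j+1}]$.

With $s=\min(s_j,s_{j+1})$, we have $3s/8\le|W_j|\le5s/8$, and $0.95s\le t_I\le1.575s$ on $W_j$. So $W_j$ is level, and the inequalities in (1) hold. For (2) with $n\ge2$, cut only at $x_{2-n},\dots,x_0$. The two end pieces are level because $I$ is.

In both cases, the top of each piece is within distance $8$ of one of the rays $\{0\}\times(0,1]$ and $\{1\}\times(0,1]$. Since $I$ is level, $h$ stays within an absolute distance of $h(I)$ on these rays.
\end{proof}

\begin{lemma}[Following a Path]\label{path}
There is an absolute constant $D_2$, and for each $m\ge1$ a number $\eta>0$, with the following property. Let $I$ be level, and let $q_0,\dots,q_m\in Y$ satisfy $d(h(I),q_0)\le D_1$ and $d(q_i,q_{i+1})\le1$. Then $I$ can be cut into level intervals of length at least $\eta|I|$, which fall into $2m+1$ nonempty consecutive blocks, labelled in order
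$$q_0,q_1,\dots,q_{m-1},q_m,q_{m-1},\dots,q_1,q_0.$$
The height of each interval is within $D_2$ of the label of its block.
\end{lemma}

\begin{proof}
Put $D_3=\max(D_1,D+3L)$ and $R=D_3+D_1+1$. We claim that if $A$ is level and $d(q,h(A))\le R$, then $A$ can be cut into level intervals of length at least $\epsilon(R)|A|/3$, one of which has height within $D_3$ of $q$.

To see this, take $J\subset A$ from (F2). Put $n=\lceil|A|/|J|\rceil$ and $\ell=|A|/n$, so that $|J|/2\le\ell\le|J|$. By (F1), each of the $n-1$ points dividing $A$ into equal parts is within $\ell/10$ of a $20\ell$-level point. Cut at these level points. The pieces are level and have lengths between $0.8\ell$ and $1.2\ell$. The top of a piece containing the midpoint of $J$ is within distance $2$ of $z_J$, so its height is within $D+3L$ of $q$. This proves the claim.

We now choose level intervals $I=A_0\supset A_1\supset\dots\supset A_m$ with $d(h(A_i),q_i)\le D_3$. Given $A_i$ with $i<m$, cut it into three by Lemma \ref{cut}(2). The middle piece has height within $R$ of $q_{i+1}$. Cut it as in the claim, with $q=q_{i+1}$, and let $A_{i+1}$ be the distinguished piece.

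All the resulting pieces of $A_i$ have length at least $\eta_0|A_i|$, where $\eta_0=\epsilon(R)/81$. By \eqref{lip}, their heights are within the absolute constant
$$D_2=D_3+L\bigl(2+\log(1/\eta_0)\bigr)$$
of $q_i$. The pieces of $A_i$ to the left and to the right of $A_{i+1}$ form the two blocks labelled $q_i$. The central block is $A_m$. Take $\eta=\eta_0^m$.
\end{proof}

\subsection{Matching the intervals}

\begin{proof}[Proof of Lemma \ref{main}]
Let $C\ge2(D_1+D_2)$ be a positive integer, and put $m=C$. Choose a path
$$h(I)=q_0,\ q_1,\ \dots,\ q_m=h'(I')$$
in $Y$, repeating vertices if necessary.

Cut $I$ into the intervals $W_j$ of Lemma \ref{cut}(1), and apply Lemma \ref{path} to each $W_j$ with this path. Merge the last block of $W_{j-1}$ with the first block of $W_j$, and call the result $B_{2mj}$. Call the other blocks of $W_j$, in order, $B_{2mj+1},\dots,B_{2mj+2m-1}$. Then $B_n$ has label $q_{\zeta(n)}$, where $\zeta(n)$ is the distance from $n$ to $2m\Z$.

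Do the same to $I'$, using the reversed path. This gives intervals $W'_j$ and blocks $B'_n$, and the label of $B'_n$ is
$$q_{m-\zeta(n)}=q_{\zeta(n+m)}.$$
So $B_{n+m}$ and $B'_n$ have the same label, and we pair them.

Each block contains at most $2/\eta$ intervals. If paired blocks contain different numbers of intervals, use Lemma \ref{cut}(2) to cut one interval of the smaller block so that the numbers agree. Then match the intervals of the two blocks in order. Every interval has height within $D_1+D_2$ of the common label, which proves (a).

Suppose $J\subset W_j$ is matched with $J'\subset W'_{j'}$. The shift by $m$ gives $j-j'\in\{0,1\}$. Also $\eta'|W_j|\le|J|\le|W_j|$, where $\eta'>0$ depends only on $m$ and the absolute constants, and the same holds for $J'$. Thus (b) and (c) follow from the inequalities in Lemma \ref{cut}(1).
\end{proof}

\section{The classification of surface bundles}\label{classify}

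\subsection{The quasi-isometric classification}

Suppose that conditions (1) and (2) of Theorem \ref{class} hold. If both monodromies are injective, then $\pi_1E=\Gamma_H$ and $\pi_1E'=\Gamma_{H'}$, and there is nothing to prove. Otherwise, lift the induced quasi-isometry $H\to H'$ to the bases by Theorem \ref{lift}, and apply Proposition \ref{extend}. This proves the ``if'' half.

\begin{proof}[Proof of Corollary \ref{image}]
The group $\Gamma_{H\cap H'}$ has finite index in both $\Gamma_H$ and $\Gamma_{H'}$, so (2) holds. A finite index subgroup of $\Mod(S)$ contains $\Z^2$, generated by powers of two disjoint Dehn twists. A monodromy with such an image cannot be injective.
\end{proof}

The converse is a holonomy argument of the kind used in \cite{Mo} and \cite{Wh3}. It rests on a standard finiteness property.

\begin{lemma}\label{finite}
Let $\Pi$ be a cocompact Fuchsian group and $A\ge1$. Only finitely many $\beta\in\Aut(\Pi)$ are at finite distance from an $(A,A)$-quasi-isometry $\tau$ with $|\tau(1)|\le A$.
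\end{lemma}

\begin{proof}
Two $(A,A)$-quasi-isometries of $\Pi$ at finite distance have the same boundary map. Every point is near the center of an ideal triangle, so by the Morse lemma their distance is bounded in terms of $A$. For a generator $s$, this applies to $x\mapsto\tau(sx)$ and $x\mapsto\beta(s)\tau(x)$, since both are at finite distance from $x\mapsto\beta(sx)$. Evaluating at $x=1$ bounds $|\beta(s)|$.
\end{proof}

Let $G$ and $G'$ be finitely generated groups with normal surface subgroups $N$ and $N'$, and let $F:G\to G'$ be a fiber respecting quasi-isometry. After a bounded change and a translation, $F$ takes each coset into a coset and $F(1)=1$. The maps
$$\phi_g:N\to N',\qquad \phi_g(n)=F(g)^{-1}F(gn),$$
are then quasi-isometries with uniform constants, and $\phi_g(1)=1$. As before, a bar denotes the action on the fiber subgroup by conjugation.

The point $gn=\bar g(n)g$ is at distance $|g|$ from $\bar g(n)$. Also $F(gn)=\overline{F(g)}(\phi_g(n))\,F(g)$ and $F(\bar g(n))=\phi_1(\bar g(n))$. Hence, for each fixed $g$,
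\begin{equation}\label{hol}
\overline{F(g)}\circ\phi_g\approx\phi_1\circ\bar g .
\end{equation}

\begin{proof}[Proof of the ``only if'' half of Theorem \ref{class}]
Take $G=\pi_1E$ and $G'=\pi_1E'$. If $\bar g_1=\bar g_2$, then \eqref{hol} gives
$$\overline{F(g_1)}^{\,-1}\circ\overline{F(g_2)}\approx\phi_{g_1}\circ\phi_{g_2}^{-1}.$$
By Lemma \ref{finite}, the left side lies in a fixed finite subset of $\Gamma_{H'}$. So $\bar g\mapsto\overline{F(g)}$ defines a map $\Gamma_H\to\Gamma_{H'}$, up to bounded ambiguity. It is coarsely Lipschitz, because adjacent elements of $\Gamma_H$ have adjacent lifts in $G$. A coarse inverse of $F$ descends in the same way. So this map is a quasi-isometry, and it respects fibers because $F$ does. This proves (2).

If $E'$ has injective monodromy, then $G'=\Gamma_{H'}$, and we have just shown that $F$ is bounded on the kernel of $G\to\Gamma_H$. This kernel is isomorphic to $\ker\rho$. So $\ker\rho$ is finite, and hence trivial. By symmetry, (1) holds.
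\end{proof}

For the last sentence of Theorem \ref{class} we use Mosher's computation of the fiber respecting quasi-isometry group, in the following weakened form. For a cocompact Fuchsian group $\Pi$, we regard $\Aut(\Pi)$ as a subgroup of the quasi-isometry group $\QI(\Pi)$.

\begin{theorem}[Mosher \cite{Mo}]\label{mosher}
Let $H\subset\Mod(S)$ be finitely generated and contain a pseudo-Anosov element. There is a cocompact Fuchsian group $\Pi$, containing $N=\pi_1S$ with finite index, such that the following holds. For every fiber respecting self quasi-isometry of $\Gamma_H$, the induced element of $\QI(N)=\QI(\Pi)$ lies in $\Aut(\Pi)$.
\end{theorem}

In particular, considering left translations gives $\Gamma_H\subset\Aut(\Pi)$.

\begin{proof}[End of the proof of Theorem \ref{class}]
An isomorphism as in the statement gives a fiber respecting quasi-isometry. Conversely, let $F:\Gamma_{H'}\to\Gamma_H$ be a fiber respecting quasi-isometry, normalized as above. Here $\phi_\alpha$ maps the fiber $N'$ of $\Gamma_{H'}$ to $N$. Define an injective homomorphism
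$$\theta:\Gamma_{H'}\to\QI(N),\qquad\theta(\alpha)=\phi_1\circ\alpha\circ\phi_1^{-1}.$$
The class $\theta(\alpha)$ is induced by the conjugate under $F$ of left translation by $\alpha$. So it lies in $\Aut(\Pi)$, by Theorem \ref{mosher}.

By \eqref{hol}, $F(\alpha)^{-1}\theta(\alpha)\approx\phi_\alpha\circ\phi_1^{-1}$. By Lemma \ref{finite}, these elements lie in a fixed finite subset of $\Aut(\Pi)$. Since $F$ is coarsely onto, each of the subgroups $\theta(\Gamma_{H'})$ and $\Gamma_H$ is covered by finitely many cosets of the other. They are therefore commensurable. The same argument applies to $\theta(N')$ and $N$.
\end{proof}

\subsection{Signature and noncommensurability}

We use three classical facts. Every homomorphism from the fundamental group of a compact manifold to $\Mod(S)$ is the monodromy of an $S$-bundle \cite{EE}. The signature of a surface bundle is the value on $\rho_*[B]$ of a fixed class in $H^2(\Mod(S);\Q)$ \cite{Me}, so pulling back by a map of degree $d$ multiplies it by $d$. Finally, $\chi(E)=\chi(S)\chi(B)$.

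\begin{proof}[Proof of Corollary \ref{sig}]
For rational $t\in(0,1]$, choose integers $d\ge1$ and $k\ge0$ with
$$t=\frac{d\chi(B)}{d\chi(B)-2k}.$$
Add $k$ handles to a connected $d$-fold cover of $B$. Let $E_t$ be the pullback of $E$ under the degree $d$ map which collapses these handles and then projects to $B$. The ratio $\sigma/\chi$ is as required. The monodromy is noninjective and its image has finite index in $H$, so Corollary \ref{image} applies. For $t<0$, reverse the orientation of the base of $E_{-t}$.

For $t=0$, choose a handlebody $V$ of genus at least two and a surjection $\pi_1V\to H$. Let $E_0$ be the boundary of the corresponding $S$-bundle over $V$. It has signature zero because it bounds. Its monodromy is noninjective with image $H$, so Corollary \ref{image} applies again.

For the last assertion, take one of the holomorphic bundles of positive signature from \cite{Ko} or \cite{At}. Pull it back along a holomorphic covering of the base with at least one branch point. The result is again a projective surface and a surface bundle of positive signature. The map of bases factors as a branched covering which is onto on $\pi_1$, followed by an unbranched covering. The first map lowers the genus, so it is not injective on $\pi_1$. Hence the new monodromy is noninjective, and we can take $t=0$.
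\end{proof}

The ratio $|\sigma|/\chi$ is a homotopy invariant and is unchanged in finite covers. For aspherical manifolds it is therefore a commensurability invariant of the fundamental group. So the quasi-isometry class of any surface bundle with noninjective monodromy and nonzero signature contains infinitely many commensurability classes of surface bundles.

Taking products with copies of a fixed bundle of nonzero signature also shows that, in every dimension $4n\ge4$, vanishing of the signature is not a quasi-isometry invariant of closed aspherical manifolds.

\section{Other applications}\label{other}

The construction in \S\ref{construct} makes no use of the fiber. In this section $\Lambda$, $\Lambda'$ and $\Lambda_i$ denote fundamental groups of closed orientable hyperbolic surfaces.

\begin{theorem}
Let $N$ be a finitely generated group.
\begin{enumerate}
\item If two noninjective homomorphisms $\Lambda\to\Aut(N)$ and $\Lambda'\to\Aut(N)$ have the same image, then $N\rtimes\Lambda$ and $N\rtimes\Lambda'$ are quasi-isometric.
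\item If $N$ has trivial center, the same holds for the extensions defined by two noninjective homomorphisms to $\Out(N)$ with the same image.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Q$ be the common image. Take $P=N\rtimes Q$ in the first case, and let $P$ be the preimage of $Q$ in $\Aut(N)$ in the second. The two groups are $P\times_Q\Lambda$ and $P\times_Q\Lambda'$. Apply Theorem \ref{lift} and Proposition \ref{extend}, with $\Phi$ the identity.
\end{proof}

The Lifting Theorem can also be applied in several factors at once.

\begin{theorem}
Let $r\ge2$, and let $\rho_i:\Lambda_i\to\Z^d$ be surjections for $1\le i\le r$. The quasi-isometry type of
$$G=\ker\bigl(\rho_1+\dots+\rho_r:\Lambda_1\times\dots\times\Lambda_r\to\Z^d\bigr)$$
depends only on $r$ and $d$.
\end{theorem}

\begin{proof}
The group $G$ is finitely generated, being a fiber product of two finitely generated groups over a finitely presented one. Let $G'$ be a second such group. Theorem \ref{lift} gives quasi-isometries $f_i:\Lambda_i\to\Lambda_i'$ with $\rho_i'\circ f_i\approx\rho_i$. Their product takes $G$ into a bounded neighborhood of $G'$, and its coarse inverse takes $G'$ into a bounded neighborhood of $G$. As in Proposition \ref{extend}, this gives a quasi-isometry $G\to G'$.
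\end{proof}

The projective groups with exotic finiteness properties constructed by Dimca, Papadima and Suciu \cite{DPS} have this form, with $d=2$ and $r\ge3$. They therefore fall into a single quasi-isometry class for each $r$.

One question remains. Is every quasi-isometry between surface bundles whose monodromy groups contain pseudo-Anosov elements fiber respecting? If so, Theorem \ref{class} is the full quasi-isometric classification of these bundles.

\end{document}
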